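\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\hl}{h_{\rm lin}}
\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}
\newcommand{\PP}{\mathcal P}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\ord}{\operatorname{ord}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{assumption}[thm]{Assumption}
\numberwithin{equation}{section}

\begin{document}

\title[A sharp restriction theorem in $\R^n$]
{$L^p$-$L^2$ Fourier restriction for hypersurfaces in $\R^n$ with at most
two vanishing principal curvatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the critical $L^p$-$L^2$ Fourier restriction exponent of a smooth
hypersurface in $\R^n$, $n\ge5$, at every point where at most two principal
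curvatures vanish and the others have the same sign. It is given by
$p_c'=2(1+\hl)$, where $\hl$ is the linear height of Ikromov and M\"uller.
No convexity, finite type or genericity is assumed. If only one curvature
vanishes, the formula holds for all $n\ge3$, and for analytic hypersurfaces the
endpoint estimate holds as well.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

Let $S\subset\R^n$ be the graph of a smooth real function $\phi$ defined near
the origin of $\R^d$, $d=n-1$, with $\phi(0)=0$ and $\nabla\phi(0)=0$. Denote
by $p_c$ the supremum of all $p$ for which the estimate
\begin{equation}\label{rest}
\Big(\int_\Omega|\widehat f(\xi,\phi(\xi))|^2\,d\xi\Big)^{1/2}
\le C\|f\|_{L^p(\R^n)},\qquad f\in\mathcal S(\R^n),
\end{equation}
holds on some neighborhood $\Omega$ of the origin.

For $n=3$, Ikromov and M\"uller \cite{IM1,IM2,IM} computed $p_c$, and proved the
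endpoint estimate, for a class of surfaces of finite type which contains the
analytic ones. When some linear coordinate system is adapted to $\phi$ in
Varchenko's sense, the answer follows from the decay of the Fourier transform
of surface measure and Greenleaf's theorem \cite{Gr}; see also Magyar \cite{Ma}.
Otherwise the restriction estimate is better than the decay predicts, and most
of their work concerns this situation.

Less is known about degenerate hypersurfaces in higher dimensions. Convex
hypersurfaces of finite line type were treated by Iosevich \cite{Io}. There the
decay estimates of \cite{BNW} again give the sharp exponent. Recent work
includes decay estimates for hypersurfaces of zero Gaussian curvature in $\R^4$
\cite{IT}, and estimates with a curvature weight for convex analytic
hypersurfaces of low dimension \cite{LO}. The purpose of this article is to find
$p_c$, in all dimensions $n\geq5$, for a class in which every singularity of a
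function of two variables occurs, in adapted or non-adapted coordinates.

\begin{assumption}\label{ass}
At most two principal curvatures of $S$ vanish at the origin, and the remaining
ones have the same sign.
\end{assumption}

The {\it linear height} $\hl=\hl(\phi)$ is the supremum of the Newton distance
of $\phi$ over all linear coordinate systems. Call a weight
$\ka\in(0,\infty)^d$ {\it admissible} if, in some linear coordinates,
$\ka\cdot\alpha\ge1$ whenever $\partial^\alpha\phi(0)\ne0$. Then $1/\hl$ is the
infimum of $|\ka|=\sum_i\ka_i$ over the admissible weights.

\begin{thm}\label{main}
Let $n\ge5$. Under Assumption \ref{ass} we have $p_c'=2(1+\hl(\phi))$.
\end{thm}

After a linear change of coordinates, and possibly a change of sign, we may write
$\xi=(x,y)\in\R^m\times\R^{d-m}$, where $d-m\le2$, and
$\phi=|x|^2+O(|\xi|^3)$. Let $x=\gamma(y)$ solve $\nabla_x\phi(x,y)=0$, and put
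$\psi(y):=\phi(\gamma(y),y)$. Then $\gamma=O(|y|^2)$, $\psi=O(|y|^3)$, and
\begin{equation}\label{split}
\phi(x,y)=\big\langle H(x,y)(x-\gamma(y)),x-\gamma(y)\big\rangle+\psi(y)
\end{equation}
with a smooth matrix function $H$ such that $H(0)=I$. The function $\psi$
determines the singularity type of $\phi$. The map $\gamma$ describes how the
singularity is bent in the ambient space. For example, if $n=5$, $N\ge4$ and
\[
\phi=(x_1-y_1^2)^2+(x_2-y_2^2)^2+y_1^N+y_2^N,
\]
then Fourier decay and Greenleaf's theorem give \eqref{rest} only for
$p'\ge2+2N/(N+2)$, whereas $p_c'=10/3$ for every $N$.

When $y$ is a single variable we obtain more.

\begin{thm}\label{one}
Let $n\ge3$, let Assumption \ref{ass} hold, and suppose that exactly one
principal curvature vanishes. Put $e:=\min\{\ord\psi,\,2\ord\gamma\}\le\infty$,
where $\ord$ denotes the order of vanishing at $0$. Then
\[
p_c'=2(1+\hl),\qquad \frac1{\hl}=\frac{n-2}2+\frac1e .
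\]
If $\phi$ is analytic, or if $\ord\psi<\infty$, then \eqref{rest} holds for
$p=p_c$.
\end{thm}

For $n=3$ this is the result of Ikromov and M\"uller on singularities of type
$A$, for which Section \ref{secone} gives a short proof.

These theorems fall short of a solution for arbitrary hypersurfaces. We do not
treat three or more vanishing curvatures, nor curvatures of mixed signs, and the
endpoint $p=p_c$ remains undecided in general when two curvatures vanish. The
signs do matter for the explicit formula in Theorem \ref{one}: for
$\phi=x_1(x_2-y^2)$ we have $e=4$, but $\hl=1$.

Theorem \ref{main} is proved by induction on scales over compact families of
polynomials. We stratify the set where the Hessian has corank two. On each
stratum the Gauss map has fibres of dimension at most two, which may be curved.
The sign condition implies that the affine hulls of different fibres are
locally separated. This allows us to separate the fibres without loss by a
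$TT^*$ argument. A single fibre is then cut into flat pieces by the
$\ell^2$ decoupling theorem of Guth, Maldague and Oh \cite{GMO}, which builds on
\cite{BD}. Decoupling was used earlier for $L^2$ restriction to degenerate
surfaces in $\R^3$ by Li \cite{Li}. The rescaling of lower order terms in
Section \ref{seccubic} follows ideas of Duistermaat \cite{Du} and Karpushkin
\cite{Ka}.

\medskip
{\bf Conventions:} We write $X\lesssim Y$ if $X\le CY$ with a constant
independent of the relevant parameters, and $X\sim Y$ if also $Y\lesssim X$.
We put $B:=[-1,1]^d$, and $F_\eta$ denotes the open $\eta$-neighborhood of a set
$F$. Polynomial phases are real and are considered modulo affine functions.
Closeness of polynomials refers to a norm $\|\cdot\|$ on the space of
polynomials of degree at most $D$, where $D$ is fixed. Constants may depend on
$D$ and on $\ve$. The Hessian of $P$ is denoted by $P''$.

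\section{The necessary condition and reduction to polynomial phases}\label{prelim}

If $\ka$ is admissible, then $|\phi|\lesssim\delta$ on the box
$|\xi_i|\le\delta^{\ka_i}$. By Knapp's example, \eqref{rest} requires
$\delta^{|\ka|}\lesssim\delta^{2(|\ka|+1)/p'}$ as $\delta\to0$. Hence
\begin{equation}\label{knapp}
p_c'\ge2(1+\hl).
\end{equation}

To a number $r>0$ we shall always associate the exponents
\[
q:=2+\frac2r,\qquad s:=1-\frac2q=\frac1{1+r},\qquad\text{so that}\quad rs=\frac2q.
\]
Put $E_Pf(z,t):=\int e^{i(z\cdot\xi+tP(\xi))}f(\xi)\,d\xi$, and let
$\N(P,\Omega,T)$ be the best constant in
\[
\|E_Pf\|^2_{L^q(\R^d\times[-T,T])}\le\N(P,\Omega,T)\,\|f\|_2^2,
\qquad f\in L^2(\Omega).
\]
This quantity is monotone and subadditive in $\Omega$, and is $O(T^{2/q})$ for
bounded $\Omega$. If $\Lambda$ is an invertible affine map, $h>0$ and
$P_\Lambda:=h^{-1}P\circ\Lambda$, then
\begin{equation}\label{scale}
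\N(P,\Lambda(\Omega),T)=\big(|\det\Lambda|\,h^{-r}\big)^s\,\N(P_\Lambda,\Omega,hT).
\end{equation}

Write $\|a\|_M$ for the $L^{q'}(\R^d)\to L^q(\R^d)$ norm of the Fourier
multiplier $a$. By interpolation,
\begin{equation}\label{interp}
\|a\|_M\lesssim\|a\|_\infty^{1-s}\,\|\check a\|_\infty^s .
\end{equation}
If $\chi\in C_0^\infty$ and $\chi\ge1_\Omega$, then the $TT^*$ argument and the
Hardy--Littlewood--Sobolev inequality in $t$ show that
\begin{equation}\label{hls}
\|\chi e^{i\la P}\|_M\lesssim\la^{-rs}\ \text{ for }\la\ge1
\quad\Longrightarrow\quad\N(P,\Omega,\infty)\lesssim1 .
\end{equation}

We say that a polynomial $P_0$ is {\it $r$-regular at $\xi_0$} if for every
$D\ge\deg P_0$ and every $\ve>0$ there is a neighborhood $\Omega$ of $\xi_0$ such
that $\N(P,\Omega,T)\lesssim(1+T)^\ve$, uniformly for $P$ of degree at most $D$
sufficiently close to $P_0$. This notion is affinely invariant. By interpolation
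with the trivial $L^\infty$ estimate, it persists when $r$ is decreased.

\begin{lemma}\label{decay}
A polynomial $P_0$ is $r$-regular at $\xi_0$ in each of the following cases.
\begin{itemize}
\item[(a)] The rank of $P_0''(\xi_0)$ is at least $2r$.
\item[(b)] After subtraction of its linear Taylor polynomial, $P_0$ has a simple
singularity at $\xi_0$, and $r\le\frac{d-2}2+\iota$. Here $\iota$ equals
$\frac12+\frac1{k+1}$, $\frac k{2k-2}$, $\frac7{12}$, $\frac59$, $\frac8{15}$
for the types $A_k$, $D_k$, $E_6$, $E_7$, $E_8$, respectively.
\end{itemize}
\end{lemma}

\begin{proof}
For $\chi$ supported near $\xi_0$ and $P$ near $P_0$, the Fourier transform of
$\chi e^{i\la P}$ is uniformly $O(\la^{-r})$. In (a) this follows by stationary
phase. In (b) it is Duistermaat's uniform estimate for unfoldings of simple
singularities \cite[Section 4.3]{Du}. Apply \eqref{interp} and \eqref{hls}.
\end{proof}

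\begin{lemma}\label{taylor}
Suppose that $\phi''(0)\ne0$, and that all Taylor polynomials of $\phi$ at $0$
of sufficiently high order are $r$-regular at $0$. Then $p_c'\le2+2/r$.
\end{lemma}

\begin{proof}
Fix $\ve>0$ and a large $D>1/\ve$. For $T\ge1$, divide a small neighborhood
$\Omega$ of $0$ into $O(T^{d\ve})$ sets of diameter at most $T^{-\ve}$. On each
of them $\phi$ differs by $O(1/T)$ from its Taylor polynomial $P$ of order $D$
at a point of the set. If $\Omega$ is small, then $P$ is close to the Taylor
polynomial at $0$. Expanding $e^{it(\phi-P)}$ into a power series, we obtain
$\N(\phi,\Omega,T)\lesssim T^{(d+1)\ve}$.

Let $0\le\chi\in C_0^\infty(\Omega)$, and decompose the kernel $E_\phi\chi$
smoothly into parts supported where $1+|t|\sim T=2^j$. Convolution with such a
part has norm $O(T^{(d+1)\ve})$ from $L^{q'}$ to $L^q$. To see this, localize to
time intervals of length $T$ and write the cut-off in $t$ as a Fourier integral.
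Its norm from $L^1$ to $L^\infty$ is $O(T^{-1/2})$. Given $p'>q$, the
interpolated norms are summable if $\ve$ is small, and \eqref{rest} follows as in
\cite{To}.
\end{proof}

\section{The case where one principal curvature vanishes}\label{secone}

The next proposition will also be needed for indefinite Hessians. Write
$\xi=(u,y)\in\R^l\times\R$, and let $P$ be smooth near $\xi_0=(u_0,y_0)$, with
$\partial_u^2P(\xi_0)$ invertible. For $v$ near $v_0:=\nabla_uP(\xi_0)$ let
$u(v,y)$ solve $\nabla_uP(u,y)=v$. Given $j\ge2$, put
\begin{gather*}
\Phi(v,y):=P(u(v,y),y)-v\cdot u(v,y),\qquad G:=\partial_y^j\Phi,\\
\Gamma(v,y):=\big\langle\partial_u^2P(u(v,y),y)\,\partial_y^ju(v,y),\,
\partial_y^ju(v,y)\big\rangle .
\end{gather*}
Since $\nabla_v\Phi=-u$ and $\partial_v^2\Phi=-(\partial_u^2P)^{-1}$, we have
\begin{equation}\label{Gamma}
\Gamma=-\big\langle(\partial_v^2\Phi)^{-1}\nabla_vG,\nabla_vG\big\rangle .
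\end{equation}

\begin{prop}\label{corone}
Let $\chi$ be smooth and supported sufficiently close to $\xi_0$. Then
\[
\|\chi e^{i\la P}\|_M\lesssim\la^{-s(l/2+1/e)},\qquad\la\ge1,
\]
in each of the following cases, where the conditions are imposed at $(v_0,y_0)$:
\begin{itemize}
\item[(a)] $G\ne0$ and $e=j$;
\item[(b)] $\Gamma\ne0$, $e=2j$ and $s<j/(j+1)$;
\item[(c)] $\Gamma=0$, $\partial_y\Gamma\ne0$, $e=2j+1$ and $s<1/2$.
\end{itemize}
In {\rm(b)} and {\rm(c)} we assume that $P$ is analytic, or that
$\partial_y^N\Phi(v_0,y_0)\ne0$ for some $N>j$. If $P$ is a polynomial, the
estimates are uniform for nearby polynomials.
\end{prop}

\begin{proof}
Let $I(v,y):=\int e^{i\la(P-v\cdot u)}\chi\,du$. Let $\zeta(v)$ be a cut-off
function of small support which equals $1$ near
$\nabla_uP(\operatorname{supp}\chi)$. By stationary phase,
\[
\zeta I=\la^{-l/2}e^{i\la\Phi}\,b,
\]
where $b=b(v,y,\la)$ is bounded in $C_0^\infty$. Moreover $(1-\zeta)I$ is
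{\it negligible}, by which we mean smaller than any power of $\la^{-1}$. Up to a
constant, the Fourier transform of $a:=\chi e^{i\la P}$ at $\la(v,\tau)$ is
$\int I e^{-i\la\tau y}dy$. Thus (a) follows from van der Corput's lemma and
\eqref{interp}.

For (b) and (c) we insert cut-offs in the variables $(v,y)$. Given a function
$\omega(v,y)$, put
\[
a[\omega](u,y):=\Big(\frac\la{2\pi}\Big)^l\int\omega\,\zeta I\,e^{i\la v\cdot u}\,dv .
\]
The Fourier transform of $a[\omega]$ is obtained by replacing $I$ by
$\omega\zeta I$ above. Let $\beta\in C_0^\infty([-2,2])$ equal $1$ on $[-1,1]$,
and let $\omega_0:=\beta(\Gamma/\sigma)$. In Case (b), $\sigma$ is a constant so
small that $\omega_0b=0$. In Case (c) we take $\sigma:=\la^{-1/(2j+1)}$. Put
\[
\omega^g:=\beta(G/g)(1-\omega_0),\qquad g_0:=(\sigma/\la)^{1/2},\qquad
\ell:=(\la g_0)^{-1/j}\sim\la^{-1/e}.
\]
Choose $g_1\sim\la^{\delta-1}/\sigma$ such that $g_0/g_1$ is a power of $2$,
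where $\delta>0$ is small and $\la$ is large. We claim that
\begin{equation}\label{mult}
\|a[\omega_0]\|_\infty\lesssim1,\qquad
\|a[\omega^g]\|_\infty\lesssim g/g_0\quad(g_1\le g\le g_0).
\end{equation}

Derivatives of order $k$ of $\omega_0$ are $O(\sigma^{-k})$, and
$\la\sigma^2\gtrsim\la^{3/5}$. So stationary phase in $v$ gives the first
estimate. For the second, Fourier inversion gives
\[
a[\omega^g]=C\int\widehat\beta(\nu)\,J\Big(\frac\nu{\la g}\Big)\,d\nu,\qquad
J(\mu):=\la^{l/2}\int e^{i\la(\Phi+\mu G+v\cdot u)}\,b\,(1-\omega_0)\,dv .
\]
Let $c>0$ be small. As $\sigma\la g\gtrsim\la^\delta$, the contribution of
$|\mu|>c\sigma$ is negligible. For $|\mu|\le c\sigma$ the phase in $J$ has a
non-degenerate Hessian. Unless $J$ is negligible on this whole interval, there is
therefore a critical point $v(\mu)$, with critical value $\Psi(\mu)$, and up to a
negligible error
\[
J(\mu)=e^{i\la\Psi(\mu)}b_1(\mu),\qquad|b_1|+\sigma|b_1'|\lesssim1 .
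\]
Here $b_1$ is a partial sum of the stationary phase expansion, so it vanishes
unless $|\Gamma(v(\mu),y)|\ge\sigma$. Since $|v'(\mu)|\lesssim1$, we may assume
that $|\Gamma(v(\mu),y)|\ge\sigma/2$ throughout the interval. By \eqref{Gamma},
\[
\Psi''(\mu)=-\big\langle(\partial_v^2\Phi+\mu\partial_v^2G)^{-1}\nabla_vG,
\nabla_vG\big\rangle=\Gamma(v(\mu),y)+O(|\mu|),
\]
so that $|\Psi''|\ge\sigma/4$. The phase in the $\nu$-integral thus has second
derivative at least $\sigma/(4\la g^2)$ in modulus, and its amplitude has bounded
variation. Van der Corput's lemma proves \eqref{mult}.

Next, the functions $G(v,\cdot)$ change monotonicity a bounded number of times.
This follows from the uniform bound on the number of isolated zeros in a compact
analytic family, or from Rolle's theorem if $\partial_y^N\Phi\neq0$. In Case (c),
$\Gamma(v,\cdot)$ is monotone. We decompose $a$ into
\[
a-a[\omega_0]-a[\omega^{g_0}],\qquad a[\omega_0],\qquad
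a[\omega^g-\omega^{g/2}]\quad(g=2^{-k}g_0>g_1),\qquad a[\omega^{g_1}].
\]
The Fourier transforms of these terms are bounded by $C\la^{-l/2}$ times
$\ell$, $\ell$, $(\la g)^{-1/j}$ and $1$, respectively. For the first and third
terms this is van der Corput's lemma of order $j$. The second term occurs only in
Case (c), where $\{y:|\Gamma|\le2\sigma\}$ has length $O(\sigma)=O(\ell)$.
Now \eqref{interp} and \eqref{mult} give
\[
\|a\|_M\lesssim(\la^{-l/2}\ell)^s
\Big(1+\sum_g(g/g_0)^{1-s-s/j}+(g_1/g_0)^{1-s}\ell^{-s}\Big).
\]
The sum converges. We have $g_1/g_0\sim\la^\delta\ell^{j}$ in Case (b) and
$g_1/g_0\sim\la^\delta\ell^{j-1}$ in Case (c). So the last term is bounded if
$\delta$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{one}]
Put $r:=(n-2)/2+1/e$. By \eqref{split}, the weight
$(\frac12,\dots,\frac12,\frac1{e'})$ is admissible for every finite $e'\le e$.
Hence $1/\hl\le r$. In view of \eqref{knapp}, both formulas follow once we know
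that $p_c'\le2+2/r$.

We take $u=x$, so that $u(0,y)=\gamma(y)$ and $\Phi(0,y)=\psi(y)$. If $e=\infty$,
stationary phase in $x$ and \eqref{hls} give \eqref{rest} with $p'=2+2/r$. If
$e=\ord\psi<\infty$, we use Proposition \ref{corone}(a) instead. Otherwise
$e=2j<\ord\psi$, with $j=\ord\gamma\geq2$. Then
\[
\Gamma(0,0)=2|\gamma^{(j)}(0)|^2\ne0,\qquad
s\le\frac{2j}{3j+1}<\frac j{j+1}.
\]
If $\phi$ is analytic or $\ord\psi<\infty$, Proposition \ref{corone}(b) and
\eqref{hls} give the endpoint estimate. In general they show that the Taylor
polynomials of high order are $r$-regular, and Lemma \ref{taylor} applies.
\end{proof}

\section{Spectral localization to the fibres of the Gauss map}\label{secloc}

In this section $r\ge1$, so that $2<q\le4$. We shall use the following uniform
decoupling theorem. It is due to Yang \cite{Ya} for $k=1$, and to Guth, Maldague
and Oh \cite{GMO} for $k=2$.

\begin{thm}\label{dec}
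Let $k\in\{1,2\}$, $2\le q\le4$, $\ve>0$ and $0<\eta<1$. Let $g$ be a polynomial
on $[-1,1]^k$ with bounded degree and bounded coefficients. Then there is a family
of convex sets $\omega\subset[-1,1]^k$, of overlap $O(\eta^{-\ve})$, such that $g$
is within $O(\eta)$ of an affine function on each $\omega$, and
\[
\|f\|_q\lesssim\eta^{-\ve}\Big(\sum_\omega\|f_\omega\|_q^2\Big)^{1/2}
\]
whenever $\widehat f$ is supported in
$\{(w,w'):w\in[-1,1]^k,\ |w'-g(w)|\le\eta\}$. Here
$\widehat{f_\omega}=1_{\omega\times\R}\widehat f$. The constants depend only on
$\ve$ and on the bounds for the degree and the coefficients.
\end{thm}

Given a polynomial $P_0$ and a set $W$, an {\it $\eta$-piece of $W$} is a convex
subset of $F_\eta$, where $F\subset W$ is a set at all of whose points $P_0$ has
the same linear Taylor polynomial.

\begin{prop}\label{cut}
Let $Z\subset B$ be an analytic submanifold on which $P_0''$ is positive
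semi-definite of rank at least $d-2$, and such that the restriction of
$\nabla P_0$ to $Z$ has constant rank. Let $Z'\subset Z$ be compact, and let
$\ve>0$. Then there is a constant $C$ such that for all small dyadic $\eta$, and
all $P$ sufficiently close to $P_0$ depending on $\eta$,
\[
\N(P,Z'_\eta,T)\le C_\eta+C\eta^{-\ve}\sum_{\eta^{-2}\le2^j\le CT}
\ \sup_K\N(P,K,2^j),\qquad T>0 .
\]
The supremum is taken over the $C\eta$-pieces $K$ of $Z$.
\end{prop}

\begin{proof}
By subadditivity we may assume that $Z'$ lies in a small neighborhood of a point
of $Z$. There the rank theorem provides an analytic parametrization $\xi(c,w)$ of
$Z$, with $c\in\R^\nu$ and $w\in\R^k$, such that
\[
\nabla P_0(\xi(c,w))=v(c),
\]
where $v$ is an embedding. The fibres $F^c:=\{\xi(c,w)\}_w$ are tangent to
$\ker P_0''$, so $k\le2$. We may take for $w$ suitable linear coordinates of
$\R^d$, ranging over a small cube, so that the fibres are graphs over $w$.

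\medskip\noindent{\bf 1. Separation of the fibres by convex sets.}
The function $\Psi:=v(c)\cdot\xi(c,w)-P_0(\xi(c,w))$ is independent of $w$. Thus
$P_0$ has the same linear Taylor polynomial at all points of $F^c$. Moreover,
$\partial_{c_i}\Psi=\partial_{c_i}v\cdot\xi(c,w)$. Hence the affine map
\[
\ell_c(\xi):=\big(\partial_{c_i}v(c)\cdot\xi-\partial_{c_i}\Psi(c)\big)_{i=1}^\nu
\]
vanishes on $F^c$. Differentiating the identity $\ell_c(\xi(c,w))=0$, we find that
at points $\xi\in F^c$ the Jacobian matrix of $c\mapsto\ell_c(\xi)$ is
\[
-\big(\langle P_0''\,\partial_{c_i}\xi,\partial_{c_j}\xi\rangle\big)_{i,j}.
\]
This matrix is invertible, because $P_0''$ is semi-definite and the vectors
$P_0''\partial_{c_i}\xi=\partial_{c_i}v$ are linearly independent. After shrinking
the neighborhoods, we therefore have
\begin{equation}\label{sep}
|\ell_c(\xi)-\ell_{c'}(\xi)|\gtrsim|c-c'|
\end{equation}
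for $\xi$ in a ball $U$ which contains the closure of the union of the fibres in
its interior.

Let $c$ run through a grid of spacing $\eta$. Choose smooth functions
$0\le\chi_c\le1$, supported in $F^c_{C\eta}$, such that $\sum_c\chi_c\ge1$ on
$Z'_\eta$. Let $\Pi_c$ be the Fourier multiplier in $z$ with symbol
$\beta_0(\xi)\beta_1(\ell_c(\xi)/\eta)$. Here $\beta_0\in C_0^\infty(U)$ and
$\beta_1\in C_0^\infty(\R^\nu)$ are fixed real functions, chosen so that the symbol
equals $1$ on the support of $\chi_c$. The $\Pi_c$ are uniformly bounded on $L^1$,
and by \eqref{sep} their symbols have bounded overlap. Interpolating between $L^1$
and $L^2$, as in \cite{TVV}, we obtain
\begin{equation}\label{hy}
\sum_c\|\Pi_cf\|_{q'}^q\lesssim\|f\|_{q'}^q .
\end{equation}

\medskip\noindent{\bf 2. Reduction to a single fibre.}
Let $M_c:=E_P\chi_cE_P^*$. This is convolution with $E_P\chi_c$, and
$M_c=\Pi_cM_c\Pi_c$. The constant $\N(P,Z'_\eta,T)$ is at most the supremum of
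$|\sum_c\langle M_cf,g\rangle|$ over all $f,g$ supported in $\R^d\times[-T,T]$
with $\|f\|_{q'}=\|g\|_{q'}=1$.

We apply a Whitney decomposition to the pairs of times $(t,t')$. The part where
$|t-t'|\lesssim\eta^{-2}$ contributes at most $C_\eta$, by \eqref{interp} and
Young's inequality. The rest consists of products $J\times J'$ of dyadic intervals
of length $2^j$ and distance $\sim2^j$, where $\eta^{-2}\le2^j\lesssim T$. Each $J$
is paired with boundedly many $J'$, and $J\cup J'$ lies in an interval of length
$2^{j+2}$. Since $q'\le2$, it suffices to estimate one such product for each $j$.
We claim that for normalized $f,g$ supported in $\R^d\times J$ and $\R^d\times J'$,
\begin{equation}\label{claim}
\sum_c|\langle M_cf,g\rangle|\lesssim\sup_c\N(P,F^c_{C\eta},2^{j+1})+C_\eta2^{-j}.
\end{equation}

Tile the two slabs by dyadic cubes $Q$ of side length $\eta2^j$, with centers
$(z_Q,t_Q)$. For fixed $c$, collect into one {\it tube} $\tau$ all $Q$ for which
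$z_Q+t_Qv(c)$ lies in a given dyadic cube of side length $\eta2^j$ in $\R^d$. A tube
contains one cube from each time layer. Write $f_Q$ and $f_\tau$ for the
corresponding restrictions of $f$.

If $P$ is close to $P_0$, then $|\nabla P-v(c)|\lesssim\eta$ on the support of
$\chi_c$. For $|t|\sim2^j$ and $|z+tv(c)|\ge C'\eta2^j$, integrations by parts show
that $E_P\chi_c(z,t)=O_{\eta,N}((2^j+|z|)^{-N})$ for every $N$. So, up to an error
$C_\eta2^{-j}$, only pairs of tubes at distance $O(\eta2^j)$ contribute. We denote
this relation by $\tau\approx\tau'$. For such a pair,
\[
|\langle M_cf_\tau,g_{\tau'}\rangle|\le
\N(P,F^c_{C\eta},2^{j+1})\,\|\Pi_cf_\tau\|_{q'}\|\Pi_cg_{\tau'}\|_{q'}.
\]

Put $m_Q:=\|f_Q\|_{q'}^{q'}$ and
$\theta_{Q,c}:=\|\Pi_cf_Q\|_{q'}/\|f_Q\|_{q'}$, omitting cubes with $f_Q=0$. Let
\[
m(\tau):=\sum_{Q\subset\tau}m_Q,\qquad
n(c,\tau):=\sum_{Q\subset\tau}m_Q\theta_{Q,c}^q .
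\]
By \eqref{hy}, $\sum_{c,\tau}n(c,\tau)\lesssim1$. As $\Pi_c$ acts only in $z$,
H\"older's inequality gives
\[
\|\Pi_cf_\tau\|_{q'}=\Big(\sum_{Q\subset\tau}m_Q\theta_{Q,c}^{q'}\Big)^{1/q'}
\le n(c,\tau)^{1/q}\,m(\tau)^s .
\]
Define $m'$ and $n'$ in the same way for $g$. Since $2/q+s=1$, another application
of H\"older's inequality yields
\[
\sum_c\sum_{\tau\approx\tau'}\|\Pi_cf_\tau\|_{q'}\|\Pi_cg_{\tau'}\|_{q'}
\lesssim\Big(\sum_c\sum_{\tau\approx\tau'}m(\tau)m'(\tau')\Big)^s .
\]
If $Q\subset\R^d\times J$ and $Q'\subset\R^d\times J'$ lie in related tubes for
some $c$, then $v(c)=-(z_Q-z_{Q'})/(t_Q-t_{Q'})+O(\eta)$. This leaves only $O(1)$
values of $c$. The last sum is therefore $\lesssim\sum_{Q,Q'}m_Qm'_{Q'}=1$, and
\eqref{claim} follows.

\medskip\noindent{\bf 3. Decomposition of a fibre.}
It remains to show that, uniformly in $c$ and $T$,
\begin{equation}\label{fibre}
\N(P,F^c_{C\eta},T)\lesssim\eta^{-\ve}\sup_K\N(P,K,T),
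\end{equation}
where $K$ ranges over $O(\eta)$-pieces. If $k=0$, then $F^c_{C\eta}$ is itself such
a piece. Otherwise $F^c$ is the graph of functions $g_1(w),\dots,g_{d-k}(w)$ whose
derivatives are bounded uniformly in $c$. At the cost of a factor
$\eta^{-O(\ve)}$, we restrict $w$ to a cube of side length $\eta^\ve$. There the
$g_i$ agree, up to $O(\eta)$, with polynomials of degree $O(1/\ve)$ with bounded
coefficients.

For fixed $t$, apply Theorem \ref{dec} to $E_Pf(\cdot,t)$ with each of these
polynomials in turn, using Fubini's theorem in the remaining variables. Then
integrate in $t$ and use Minkowski's inequality. We obtain
\[
\|E_Pf\|_{L^q(\R^d\times[-T,T])}^2\lesssim\eta^{-O(\ve)}
\sum_\omega\|E_P(1_{\{w\in\omega\}}f)\|_{L^q(\R^d\times[-T,T])}^2 ,
\]
where the $\omega$ are intersections of sets from Theorem \ref{dec}. They are
convex and have overlap $\eta^{-O(\ve)}$. On each $\omega$ all $g_i$ are affine up
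to $O(\eta)$, so the part of $F^c_{C\eta}$ above $\omega$ lies in an
$O(\eta)$-piece. After renaming $\ve$, this proves \eqref{fibre}.
\end{proof}

The next proposition carries out the induction on scales. Let $\K$ be a compact set
of polynomials of degree at most $D$. For $0<\delta\le1$ let $\PP_\delta$ be a
family of polynomials within distance $\delta$ of $\K$, increasing in $\delta$. Let
$A:\PP_1\to(0,\infty]$ be bounded away from zero.

\begin{prop}\label{iter}
Suppose that for every $P_0\in\K$ there is a compact semi-algebraic set
$W\subset B$ with the following properties.
\begin{itemize}
\item[(i)] On $W$, $P_0''$ is positive semi-definite of rank at least $d-2$.
\item[(ii)] $P_0$ is $r$-regular at every point of $B\setminus W$.
\item[(iii)] For every $C_1$ there is $C_2$ such that the following holds when
$\eta$ is small and $P\in\PP_1$ is close to $P_0$, depending on $\eta$. Every
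$C_1\eta$-piece of $W$ is covered by at most $C_2$ affine images $\Lambda(B)$. For
each of them there is $h\le C_2\eta^2$ such that $P_\Lambda=h^{-1}P\circ\Lambda$
belongs to every $\PP_\delta$ which contains $P$, and
\[
|\det\Lambda|\,h^{-r}A(P_\Lambda)\le C_2A(P).
\]
\end{itemize}
Then for every $\ve>0$ there is $\delta>0$ such that
\[
\N(P,B,T)\lesssim A(P)^s(1+T)^\ve,\qquad P\in\PP_\delta,\ T>0 .
\]
\end{prop}

\begin{proof}
Let $C_*=C_*(\delta,T_0)<\infty$ be the best constant in this estimate for
$P\in\PP_\delta$ and $T\le T_0$. Fix $P_0\in\K$. Stratify $W$ into analytic
manifolds $Z_1,\dots,Z_L$, on each of which $\nabla P_0$ has constant rank, in such a
way that every union $Z_1\cup\dots\cup Z_i$ is closed.

Suppose that $Z_1\cup\dots\cup Z_{i-1}$ has been covered by an open set $O_{i-1}$,
where $O_0=\emptyset$. Then $Z':=Z_i\setminus O_{i-1}$ is compact. By Proposition
\ref{cut}, (iii) and \eqref{scale}, for small $\eta$ and $T\le T_0$ we have
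\begin{align*}
\N(P,Z'_\eta,T)&\le C_\eta+C\eta^{-\ve}C_*A(P)^s
\sum_{\eta^{-2}\le2^j\le CT}(\eta^22^j)^\ve\\
&\le C_\eta+C'\eta^{\ve}C_*A(P)^sT^\ve .
\end{align*}
Choose $\eta$ so that $C'\eta^\ve\le1/(2L)$, and put $O_i:=O_{i-1}\cup Z'_\eta$.
On the compact set $B\setminus O_L$ we use (ii). Adding up, we obtain
\[
\N(P,B,T)\le\big(C+\tfrac12C_*\big)A(P)^s(1+T)^\ve,\qquad T\le T_0,
\]
for all $P\in\PP_\delta$ in some neighborhood of $P_0$. Neither this neighborhood
nor $C$ depends on $\delta$ or $T_0$. Finitely many such neighborhoods cover $\K$,
and hence also $\PP_\delta$ if $\delta$ is small. Thus $C_*\le C+C_*/2$, uniformly
in $T_0$.
\end{proof}

\section{Two vanishing curvatures: the case where $1/\hl\le(m+1)/2$}\label{secflat}

From now on $\xi=(x,y)\in\R^m\times\R^2$, with $m=n-3\ge2$. We say that a convex set
$K$ is {\it $h$-flat} for $P$ if $P$ is within $h$ of an affine function on $K$. Put
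\[
A(P):=\sup\big\{|K|\,h^{-r}:\ h>0,\ K\subset2B\text{ is $h$-flat for }P\big\}.
\]
Let $\K$ be the set of polynomials of degree at most $D$ with
$\|P-|x|^2\|\le c_0$, where $c_0$ is so small that $\partial_x^2P\ge I$ on $2B$.
Taking $K=B$, we see that $A\gtrsim1$ on $\K$.

\begin{prop}\label{flat}
Let $1\le r\le(m+1)/2$ and $\ve>0$. Then
$\N(P,B,T)\lesssim A(P)^s(1+T)^\ve$ for all $P\in\K$ and $T>0$.
\end{prop}

\begin{proof}
We apply Proposition \ref{iter} with $\PP_\delta=\K$. Let $W$ be the set of points
of $B$ at which $P_0''$ has rank $m$. As $P_0''$ has at least $m$ positive
eigenvalues, (i) holds. Lemma \ref{decay}(a) gives (ii).

To verify (iii), let $K$ be a $C_1\eta$-piece of $W$. Replacing $K$ by $K_\eta$, we
may assume that it contains a ball of radius $\eta$. For small $\eta$ it lies in
$\frac32B$. By Taylor's formula, $K$ is $O(\eta^2)$-flat for $P_0$, and hence for
$P$ if $\|P-P_0\|\le\eta^2$. Since $\partial_x^2P\ge I$, the sections of $K$ with
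fixed $y$ have diameter $O(\eta)$. The central section of the John ellipsoid of $K$
is therefore comparable to a ball of radius $\eta$. Consequently there is an affine
map
\[
\Lambda_0(x,y)=\xi_0+(\eta x+L_1y,\,L_2y),\qquad
\Lambda_0(cB)\subset K\subset\Lambda_0(CB).
\]
By the equivalence of norms on polynomials, $\eta^{-2}P\circ\Lambda_0$ has bounded
coefficients, modulo affine functions.

For $\xi^*\in\Lambda_0^{-1}(K)$ and a small constant $\rho$, put
\[
\Lambda(x,y):=\Lambda_0\big(\xi^*+(\rho Vx,\rho^2y)\big),\qquad h:=\rho^2\eta^2,
\]
where $V:=(\frac12\partial_x^2P(\Lambda_0\xi^*))^{-1/2}$. Then
$P_\Lambda=|x|^2+O(\rho)$. If $\rho$ is sufficiently small, independently of $\eta$,
then $P_\Lambda\in\K$ and $\Lambda(2B)\subset2B$. Boundedly many of the sets
$\Lambda(B)$ cover $K$. Finally, if $K'\subset2B$ is $h'$-flat for $P_\Lambda$, then
$\Lambda(K')$ is $hh'$-flat for $P$. This shows that
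$|\det\Lambda|\,h^{-r}A(P_\Lambda)\le A(P)$.
\end{proof}

\begin{lemma}\label{vol}
Let $r<1/\hl(\phi)$, and let $\phi_D$ be the Taylor polynomial of $\phi$ at $0$ of
sufficiently large order $D$. Then $|K|\lesssim h^r$ whenever $P$ is a polynomial of
bounded degree close to $\phi_D$, and $K$ is an $h$-flat set for $P$ which lies
sufficiently close to $0$.
\end{lemma}

\begin{proof}
For every orthogonal matrix $O$, the point $(1/r,\dots,1/r)$ belongs to the Newton
polyhedron of $\phi\circ O$. Hence it dominates a convex combination of finitely many
multi-indices $\alpha^i$ with $|\alpha^i|\ge2$ and
$\partial^{\alpha^i}(\phi\circ O)(0)\ne0$. These derivatives remain bounded away from
zero under small changes of $O$, of the base point and of the phase. By compactness,
finitely many such systems of multi-indices serve for all $O$.

Now $K$ contains a rectangle of comparable volume, with side lengths
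$\sigma_1,\dots,\sigma_d\le1$ and axes given by some $O$. Rescaling it to the unit
cube, we deduce from the flatness that $\sigma^{\alpha^i}\lesssim h$ for each $i$.
Taking the weighted geometric mean gives $(\sigma_1\cdots\sigma_d)^{1/r}\lesssim h$.
\end{proof}

We can now prove Theorem \ref{main} when $1/\hl\le(m+1)/2$. If $1/\hl\le m/2$, it
follows from \eqref{knapp} and Lemmas \ref{decay}(a) and \ref{taylor}. Otherwise let
$m/2\le r<1/\hl$. For a small fixed $\rho$ and all $P$ close to $\phi_D$, the
polynomials $\rho^{-2}P(\rho x,\rho^2y)$ lie in $\K$. By Lemma \ref{vol}, $A$ is
bounded on them. Proposition \ref{flat} shows that $\phi_D$ is $r$-regular at $0$. We
apply Lemma \ref{taylor} and let $r\to1/\hl$.

\section{The remaining cases, where $\psi$ has a cubic term}\label{seccubic}

If $1/\hl>(m+1)/2$, Lemma \ref{decay}(a) is no longer sufficient at points of corank
one. We shall use Proposition \ref{corone} there, and iterate in smaller families.

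We give the variables $x_i$ the weight $\frac12$, and consider two kinds of weighted
homogeneous polynomials of weight one. In both, $c\in\R^m$ and $b_1,b_2\in\R$.

\medskip\noindent{\bf Type D$(e)$, for an integer $e\ge4$.} Here $y_1$ and $y_2$ have
the weights $\frac1e$ and $\frac{e-1}{2e}$, and the polynomial is
\[
|x-c\,y_1^{e/2}|^2+y_1y_2^2+b_1y_1^{(e+1)/2}y_2+b_2y_1^e,\qquad
|c|^2+b_1^2+|b_2|=1 .
\]
It is understood that $c=0$ if $e$ is odd, and $b_1=0$ if $e$ is even.

\medskip\noindent{\bf Type E.} Here $y_1$ and $y_2$ have the weights $\frac14$ and
$\frac13$, and the polynomial is
\[
|x-c\,y_1^2|^2+y_2^3+b_2y_1^4,\qquad|c|^2+|b_2|=1 .
\]

We denote the full weight by $\ka$, and the dilation $\xi_i\mapsto h^{\ka_i}\xi_i$ by
$\delta_h$. Thus $|\ka|=\frac{m+1}2+\frac1{2e}$ for type D$(e)$, and
$|\ka|=\frac{m+1}2+\frac1{12}$ for type E. If the coefficients $c,b_1,b_2$ are not all
zero, their normalization can be achieved by rescaling $y_1$ and $y_2$. Every
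polynomial of weight one which is close to one of these normal forms is brought into
normal form by a weight preserving linear map close to the identity.

\begin{prop}\label{cubic}
A polynomial of type {\rm D}$(e)$ or {\rm E}, plus arbitrary terms of weight greater
than one, is $|\ka|$-regular at the origin.
\end{prop}

\begin{proof}
We treat the types D$(e)$ by induction on $e$, and then type E. Put $r:=|\ka|$, and
note that $s<1/2$.

Write $P=P_\le+P_>$, where $P_\le$ consists of the monomials of weight at most one.
Let $\K$ be the compact set of all $P=P_\le$ whose part of weight one is a normal form
of the given type and whose other coefficients are bounded by $1$. Let
\[
\PP_\delta:=\{P:\ P_\le\in\K,\ \|P_>\|\le\delta\},\qquad A:=1 .
\]
It suffices to verify the hypotheses of Proposition \ref{iter}. Indeed, given
$\delta$, all polynomials close to the one in the statement are brought into
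$\PP_\delta$ by a fixed rescaling $P\mapsto h^{-1}P\circ\delta_h$, followed by a linear
map close to the identity.

Let $P_0\in\K$, with part $P^\ka$ of weight one. We have
$P_0=|x-\gamma(y)|^2+\psi(y)$, where $\gamma$ and $\psi$ now denote polynomials with
monomials of weight at most $\frac12$ and at most $1$, respectively. Given a point
$\xi^*=(x^*,y^*)$, put $X:=x^*-\gamma(y^*)$. Modulo affine functions,
\begin{equation}\label{psiX}
P_0=|x-X-\gamma(y)|^2+\psi_X(y),\qquad\psi_X:=\psi-2X\cdot\gamma .
\end{equation}
Thus the corank of $P_0''(\xi^*)$ equals that of $\psi_X''(y^*)$.

Let $\Sigma$ be the linear shear which first replaces $x$ by $x+\gamma'(y^*)y$, and
then $y_2$ by $y_2+\vartheta y_1$. We choose $\vartheta$ so as to remove from the cubic
Taylor term of $\psi_X$ at $y^*$ the monomial $y_1^2y_2$ for type D$(e)$, and
$y_1y_2^2$ for type E. The shear depends polynomially on $\xi^*$, and
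$P_0(\xi^*+\Sigma\xi)$ equals $P^\ka(\xi)$ plus terms of lower weight. We let $W$ be the
set of all $\xi^*\in B$ for which these lower terms are affine. This set is compact and
semi-algebraic, and it satisfies (i).

\medskip\noindent{\bf 1. Verification of (iii).}
Let $K\subset F_{C_1\eta}$ be a piece of $W$, and choose $\xi^*\in F$ within distance
$C_1\eta$ of $K$. In the coordinates given by $\xi^*+\Sigma\xi$, the set $F$ consists of
critical points of $P^\ka$ of corank two. The origin is the only such point, except for
type E with $b_2=0$. In that case these points form the parabola $x=cy_1^2$, $y_2=0$,
where $|c|=1$. A convex set in the $O(\eta)$-neighborhood of this parabola has length
$O(\eta^{1/2})$ in $y_1$.

In all cases, therefore, $K\subset\xi^*+\Sigma\delta_h(\frac12B)$, where $h=C_2\eta^2$
and $C_2$ is large. If $P$ is close to $P_0$, depending on $\eta$, then
$h^{-1}P(\xi^*+\Sigma\delta_h\,\cdot)$ is close to $P^\ka$. So there is a weight
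preserving linear map $V$, close to the identity, such that
$\Lambda:=\xi^*+\Sigma\delta_hV$ satisfies $K\subset\Lambda(B)$ and
$(P_\Lambda)_\le\in\K$. Composition with $\Lambda$ does not raise weights. Hence
$(P_\Lambda)_>$ arises from $P_>$ alone, and
\[
\|(P_\Lambda)_>\|\le Ch^{c_1}\|P_>\|\le\|P_>\|
\]
for some $c_1>0$ and small $\eta$. As $|\det\Lambda|\sim h^r$, we have proved (iii).

\medskip\noindent{\bf 2. Verification of (ii) for type D$(e)$.}
After a shear in $x$ we may assume that $\gamma$ depends on $y_1$ only. Then
\[
\psi_X=(y_1-a)y_2^2+\alpha_1(y_1)y_2+\alpha_0(y_1),
\]
where $\deg\gamma\le e/2$, $\deg\alpha_1\le(e+1)/2$ and $\deg\alpha_0\le e$. The
coefficients of these maximal orders are $c$, $b_1$ and $b_2$. Let $\xi^*\notin W$.
Points of corank zero are covered by Lemma \ref{decay}(a).

{\it Corank two.} In the coordinates $\xi^*+\Sigma\xi$ the phase has the same form,
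with $a=0$, $\ord\gamma\ge2$ and $\ord\alpha_1,\ord\alpha_0\ge3$. Put
\[
e':=\min\{2\ord\gamma,\ 2\ord\alpha_1-1,\ \ord\alpha_0\}.
\]
Since $\xi^*\notin W$, we have $e'<e$. If $e'=3$, the singularity is $D_4$, and Lemma
\ref{decay}(b) applies. Otherwise the principal part is of type D$(e')$, and the
induction hypothesis applies.

{\it Corank one, with $y_1^*=a$.} Here $\partial_2^2\psi_X(y^*)=0$, so also
$\partial_1\partial_2\psi_X(y^*)=0$, while $\partial_1^2\psi_X(y^*)\ne0$. Because of the
term $(y_1-a)y_2^2$, eliminating $y_1$ leaves a function of $y_2$ of order exactly
four. The singularity is $A_3$, and Lemma \ref{decay}(b) applies.

{\it Corank one, with $y_1^*\ne a$.} We use Proposition \ref{corone} with $u=(x,y_2)$,
so that $l=m+1$. By \eqref{hls}, it suffices to obtain the decay exponent
$l/2+1/(e+1)$, which exceeds $r$. Put $Y:=\partial_2\psi_X(y^*)$. Up to a constant,
\[
\Phi(v_0,y_1)=\alpha_0(y_1)-\frac{(\alpha_1(y_1)-Y)^2}{4(y_1-a)} .
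\]
The product of this function with $y_1-a$ is a polynomial of degree at most $e+1$. So,
if $\Phi(v_0,\cdot)$ is not affine, one of its derivatives of order $2\le j\le e+1$ is
non-zero at $y_1^*$. Then Proposition \ref{corone}(a) applies.

If $\Phi(v_0,\cdot)$ is affine, then $\varrho:=(Y-\alpha_1)/(2(y_1-a))$ is a
polynomial, and
\[
u(v_0,y_1)=(X+\gamma(y_1),\varrho(y_1)),\qquad
\Phi(v_0,y_1)=\alpha_0-(y_1-a)\varrho^2 .
\]
Let $j\le e/2$ be the degree of $u(v_0,\cdot)$. If $j\le1$, then $\deg\gamma\le1$,
$\deg\alpha_1\le2$ and $\deg\alpha_0\le3$. This would force $c=b_1=b_2=0$, so $j\ge2$.
The derivative $\partial_{y_1}^ju(v_0,\cdot)=(w,w')$ is a non-zero constant vector, and
\[
\Gamma(v_0,y_1)=2|w|^2+2(y_1-a)(w')^2 .
\]
Hence either $\Gamma\ne0$ or $\partial_{y_1}\Gamma\ne0$ at $y_1^*$. As $2j+1\le e+1$,
part (b) or (c) of Proposition \ref{corone} gives what we need.

\medskip\noindent{\bf 3. Verification of (ii) for type E.}
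Here $\gamma=cy_1^2$ modulo affine functions. The function $\psi_X-b_2y_1^4$ is a cubic
polynomial in which $y_2^3$ has coefficient $1$.

Suppose that $b_2\ne0$. After a weighted dilation, $\psi_X$ plus any affine function is
an arbitrarily small deformation of $y_2^3+b_2y_1^4$. Its critical points are therefore
of type $A_k$ with $k\le5$, $D_4$, $D_5$ or $E_6$ (see \cite{AGV}), and Lemma
\ref{decay}(b) applies.

Suppose that $b_2=0$, so that $c\ne0$. A critical point of corank one of a cubic
polynomial in two variables is either isolated or lies on a line of critical points.
In the first case it is of type $A_k$ with $k\le4$, by B\'ezout's theorem, and Lemma
\ref{decay}(b) applies. In the second case the line is not parallel to the $y_2$-axis.
We may then take $u=(x,y_2)$ in Proposition \ref{corone}, and we find
$\partial_{y_1}^2u=(2c,0)$. Thus $\Gamma=8|c|^2\ne0$ for $j=2$, and part (b) applies.

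Finally, let $\xi^*$ have corank two. If the cubic part of $\psi_X$ is a cube, then
$\xi^*\in W$. If it has distinct factors, the singularity is $D_4$. Otherwise it has a
double zero line, which is not the $y_2$-axis. Along this line $\gamma$ has a non-zero
quadratic term. So the point is of type D$(4)$, which has been treated.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{main}]
If no curvature vanishes, this is the Stein--Tomas theorem. If one vanishes, it is
contained in Theorem \ref{one}. By Section \ref{secflat}, we may thus assume that two
curvatures vanish and that $1/\hl>(m+1)/2$. In view of \eqref{knapp} and Lemma
\ref{taylor}, it suffices to find an admissible weight $\ka$ such that the Taylor
polynomials of $\phi$ of high order are $|\ka|$-regular at $0$.

We return to the functions $\gamma,\psi$ of \eqref{split}, and give each $x_i$ the
weight $\frac12$. Weights $(\ka_1,\ka_2)$ for $y$ are then admissible if all monomials of
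$\psi$ have weight at least $1$ and all monomials of $\gamma$ have weight at least
$\frac12$. By assumption, $\ka_1+\ka_2-\frac12$ has a positive lower bound over such
pairs. In particular $(\frac14,\frac14)$ is not admissible, so the cubic part $\psi_3$ of
$\psi$ is non-zero. After a linear change in $y$, three cases remain.

\smallskip
{\bf 1. Case: $\psi_3$ has three distinct complex factors.} The singularity is $D_4$ and
$(\frac13,\frac13)$ is admissible. Lemma \ref{decay}(b) applies.

\smallskip
{\bf 2. Case: $\psi_3=y_1y_2^2$.} Put
\[
e:=\min\{2\ord\gamma(\cdot,0),\ 2\ord\partial_2\psi(\cdot,0)-1,\ \ord\psi(\cdot,0)\}\ge4 .
\]
The pair $(\frac1{e'},\frac{e'-1}{2e'})$ is admissible for every finite $e'$ with
$4\le e'\le e$. Hence $e<\infty$. The principal part of $\phi$ is of type D$(e)$, and
Proposition \ref{cubic} applies.

\smallskip
{\bf 3. Case: $\psi_3=y_2^3$.} If $y_1^2$ occurs in $\gamma$ or $y_1^4$ occurs in $\psi$,
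then the principal part for the admissible pair $(\frac14,\frac13)$ is of type E, and
Proposition \ref{cubic} applies. Assume that neither occurs. As $(\frac16,\frac13)$ is not
admissible, $\psi$ contains $y_1^3y_2$ or $y_1^5$. If it contains $y_1^3y_2$, the
singularity is $E_7$ and $(\frac29,\frac13)$ is admissible. If not, the singularity is
$E_8$ and $(\frac15,\frac13)$ is admissible. In both cases Lemma \ref{decay}(b) completes
the proof.
\end{proof}

\end{document}
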